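\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\NP}{{\mathcal N}_+}
\newcommand{\e}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Newton polygons and Gromov hyperbolicity]
{Newton polygons and Gromov hyperbolicity\\ of domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

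\begin{abstract}
We determine which smoothly bounded pseudoconvex domains of finite type in $\C^3$ are Gromov hyperbolic for the Kobayashi distance. Gromov hyperbolicity forces the Newton polygon at every boundary point to have a single nondegenerate edge in suitable coordinates; that is, every boundary point is semiregular ($h$-extendible). It holds if and only if the domain and all its limit models have this property, and this is in turn equivalent to the subconvergence of the scaling method along every sequence. In particular, every domain of type at most $4$ in $\C^3$ is Gromov hyperbolic, while a Reinhardt domain of type $6$ need not be. In $\C^4$ the problem changes its nature. To each smooth plane curve $Y$ we attach a domain of finite type which is Gromov hyperbolic if and only if there is a nonconstant morphism from the affine line to $\PP^2\setminus Y$.
\end{abstract}

\maketitle
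\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded pseudoconvex domain in $\C^{n+1}$ with $C^\infty$ boundary. Let $r$ be a smooth defining function on $\C^{n+1}$ which equals the signed distance near $\partial\Omega$. The {\it type} of $p\in\partial\Omega$ in the sense of D'Angelo \cite{Dan82} is
\[
\Delta_1(\partial\Omega,p)=\sup_\gamma\frac{\ord(r\circ\gamma)}{\ord(\gamma-p)},
\]
where $\gamma$ runs over the nonconstant germs of holomorphic curves at $p$. We call $\Omega$ a {\it domain of finite type} if this number is finite at every point.

Finite type is often regarded as a weak form of negative curvature. The large-scale form of negative curvature is Gromov hyperbolicity, and we say that $\Omega$ is {\it Gromov hyperbolic} if its Kobayashi distance $k_\Omega$ is. This paper deals with the following problem.

\begin{question}
Which domains of finite type are Gromov hyperbolic?
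\end{question}

A domain of finite type is known to be Gromov hyperbolic in these cases:
\begin{enumerate}
\item[(A)] it is strictly pseudoconvex (Balogh--Bonk \cite{BB00});
\item[(B)] it is convex (Zimmer \cite{Zim16}) or $\C$-convex (Sarkar \cite{Sar26});
\item[(C)] it lies in $\C^2$ (Fiacchi \cite{Fia22});
\item[(D)] its Levi form has corank at most one (Zhang \cite{Zha22}).
\end{enumerate}
These results suggested that there might be no exceptions. Recently, however, Edigarian \cite{Edi26} showed that
\begin{equation}\label{eq:Edi}
\{(x,y,w)\in\C^3:|w|^2+|xy(x-y)|^2+|x|^8+|y|^8<1\}
\end{equation}
is not Gromov hyperbolic. Thus an invariant finer than the type is needed. The cubic in \eqref{eq:Edi} also occurs in Kamimoto's study of order of contact through Newton polyhedra, in an example which is degenerate in every coordinate system \cite[Remark 1.5]{Kam21}. We show that Newton polygons in fact answer Question~1 in $\C^3$.

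We first recall the relevant notions. A {\it weight} $a\in\N^n$ defines the dilations $t\bullet z=(t^{a_1}z_1,\dots,t^{a_n}z_n)$. A real polynomial $P$ is {\it homogeneous} of degree $d$ if $P(t\bullet z)=t^dP(z)$ for $t>0$. A {\it null orbit} of $P$ is a curve $\{t\bullet c:t\in\C\}$, $c\ne0$, on which $P$ vanishes identically.

Let $n=2$. Holomorphic coordinates $(z,w)=(x,y,w)$ centered at $p$ are {\it normalized} if a defining function takes the form
\begin{equation}\label{eq:norm}
\Re w+F(z)+O(|w||z|+|w|^2),
\end{equation}
where $F$ has no pure terms of degree at most $N$, for some $N$ larger than the type of $p$. The {\it Newton polygon} $\NP(F)$ is the convex hull of the quadrants $I+J+\R_{\ge0}^2$, taken over the monomials $z^I\bar z^J$ in the Taylor series of $F$. Its bounded sides are called {\it edges}. For an edge $\kappa$, let $F_\kappa$ be the sum of the terms with $I+J\in\kappa$. It is homogeneous for the weight normal to $\kappa$.

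The point $p$ is {\it semiregular}, or {\it $h$-extendible} (\cite{DH94}, \cite{Yu94}), if in some normalized coordinates $\NP(F)$ has only one edge $\kappa$ and $F_\kappa$ has no null orbit. For this form of the definition see \cite[Section 12]{Kam21}.

\begin{theorem}\label{thm:A}
If a domain of finite type in $\C^3$ is Gromov hyperbolic, then all its boundary points are semiregular.
\end{theorem}

In particular, by \cite[Theorems 1.3 and 1.4]{Kam21}, such a domain has canonical coordinates at every boundary point, and its regular and singular types agree everywhere. Theorem~\ref{thm:A} is proved in Section~6.

The converse is false, because a second edge may appear at intermediate scales. To obtain an equivalence we have to take rescaled limits into account. For a real polynomial $Q$ on $\C^n$ we write
\[
\rho_Q(z,w)=\Re w+Q(z),\qquad D_Q=\{\rho_Q<0\}.
\]

\begin{definition}\label{def:model}
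A {\it model} is a plurisubharmonic polynomial $Q$ without pure terms whose part $Q_0$ of highest degree, for some weight, has no null orbit.

Let $p_\nu\in\partial\Omega$ and $0<\delta_\nu\to0$. A {\it scaling} along $(p_\nu,\delta_\nu)$ is a sequence of maps
\begin{equation}\label{eq:scal}
\Phi_\nu(z,w)=p_\nu+U_\nu\bigl(\varphi_\nu(z),\,\delta_\nu w+h_\nu(z)\bigr).
\end{equation}
Here $U_\nu$ is unitary and sends $(0,1)$ to the outer unit normal at $p_\nu$, $\varphi_\nu$ is a polynomial automorphism of $\C^n$ fixing $0$, and $h_\nu$ is a holomorphic polynomial with $h_\nu(0)=0$. The scaling {\it converges} if, for some model $Q$,
\[
\delta_\nu^{-1}\,r\circ\Phi_\nu\longrightarrow\rho_Q\quad\text{in }C^\infty_{\rm loc}(\C^{n+1}).
\]
In this case $Q$ is called a {\it limit model} of $\Omega$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:B}
For a domain $\Omega\subset\C^3$ of finite type, the following are equivalent.
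\begin{enumerate}
\item[(i)] $\Omega$ is Gromov hyperbolic.
\item[(ii)] Every point of $\partial\Omega$ is semiregular, and so is every point of $\partial D_Q$ for each limit model $Q$ of $\Omega$.
\item[(iii)] Every sequence $(p_\nu,\delta_\nu)$ has a subsequence along which there is a convergent scaling.
\end{enumerate}
The implication {\rm(iii)}$\Rightarrow${\rm(i)} holds in all dimensions.
\end{theorem}

The proof is given in Section~7. Along a given sequence, it produces the scaling from finite jets of $r$ in finitely many steps, or else stops at a point which is not semiregular. It also gives a new positive case.

\begin{corollary}\label{cor:4}
Let $\Omega\subset\C^3$ be of finite type, and suppose that the type is $4$ wherever the Levi form is zero. Then $\Omega$ is Gromov hyperbolic. This applies to all domains of type at most $4$.
\end{corollary}

The restriction to $\C^3$ is essential. Already in $\C^4$, Question~1 contains a problem of algebraic geometry.

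\begin{theorem}\label{thm:C}
Let $h$ be a form of degree $d\ge2$ on $\C^3$ which defines a smooth curve $Y\subset\PP^2$, and let $N>d$ be an integer. The domain
\[
\Omega_h=\{(z,w)\in\C^3\times\C:|w|^2+|h(z)|^2+|z|^{2N}<1\}
\]
is Gromov hyperbolic if and only if there is a nonconstant algebraic morphism $\C\to\PP^2\setminus Y$.
\end{theorem}

This theorem is proved in Section~8.

\begin{remark}\label{rem:ex}
(1) At a semiregular point, the term of lowest order of $F$ vanishes on at most one complex line. Hence Theorem~\ref{thm:A} applies to \eqref{eq:Edi}. It also shows that the Reinhardt domain
\[
|w|^2+|x|^6+|xy|^2+|y|^6<1
\]
from \cite[Remark 13.5]{Kam21} is not Gromov hyperbolic. This domain has type $6$ and is Newton nondegenerate. So Corollary~\ref{cor:4} does not extend to type $6$.

(2) The limit models cannot be omitted from (ii). The domain
\[
|w+1|^2+|x|^6+|y|^6+|wxy|^2+|w|^8(|x|^2+|y|^2)<1
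\]
is strictly pseudoconvex except at the origin, which is semiregular. Choose $w_\e$ with $|w_\e+1|=1$ and $|w_\e|=\e$. The maps
$(z,w)\mapsto(\e z,\,w_\e+\frac12\e^6(1+w_\e)w)$
yield the limit model $|x|^6+|xy|^2+|y|^6$. Therefore the domain is not Gromov hyperbolic.

(3) The domain $\Omega_h$ is strictly pseudoconvex off the circle $z=0$. Along this circle the type is $2N$ and Catlin's multitype is $(1,2d,2d,2d)$, whatever $h$ is. These points are not semiregular. Nevertheless $\Omega_h$ is Gromov hyperbolic whenever some line meets $Y$ in a single point. This happens for $d\le3$ and for all Fermat curves. For very general $h$ of degree $d\ge5$, every rational curve meets $Y$ in at least three points of its normalization \cite{Che04}, and then $\Omega_h$ is not Gromov hyperbolic.
\end{remark}

We sketch the proof of Theorem~\ref{thm:A}. At a point which is not semiregular we select an edge whose polynomial $P$ has a null orbit. Near the point at infinity of this orbit, $D_P$ resembles the product of a punctured disc and a strictly pseudoconvex domain in $\C^2$. Such a product contains arbitrarily large flat squares. The difficulty is that $D_P$ contains entire curves, so normal families are not available, and analytic discs might take shortcuts far away. We exclude shortcuts in $D_P$ by a barrier on a chart at infinity, or by the hyperbolicity of a level curve. We then exclude them in the original domain by the three circles theorem.

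Several ingredients have a history. The level curves of the cubic are at the heart of Edigarian's example, and the rank one case below is its general form. That the removal of a complex hyperplane destroys Gromov hyperbolicity was shown for $\C$-convex domains in \cite{NT18}. The structure of bihomogeneous plurisubharmonic polynomials used in Section~5.2 is due to Bharali and Stens\o nes \cite{BS09}. Scaling goes back to Pinchuk \cite{Pin91}; for the localization of discs and the stability of the Kobayashi metric compare \cite{Ber94} and \cite{Yu95}. Proposition~\ref{prop:crit} is a coarse relative of the expansion criterion of Wang and Zimmer \cite{WZ24}.

Sections 2--4 contain preparations on Newton polygons, analytic discs and metric geometry. Section~5, on homogeneous polynomials with a null orbit, is the core of the paper. The three theorems are proved in Sections 6--8.

\medskip
{\it Notation and conventions.}
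\begin{itemize}
\item $\D_\tau=\{t\in\C:|t|<\tau\}$ and $\D=\D_1$. A {\it disc in $D$} is a holomorphic map $f:\D\to D$, and $f(0)$ is its {\it center}.
\item $K_D$ is the Kobayashi--Royden metric, normalized by $K_\D(0;v)=|v|$. Its integrated distance is $k_D$.
\item $\delta(\cdot)$ is the Euclidean distance to $\partial\Omega$, also called the depth. For $p\in\partial\Omega$, $p_\delta$ is the point of depth $\delta$ on the inner normal at $p$.
\item Pure terms are holomorphic or antiholomorphic monomials, constants included. We abbreviate plurisubharmonic to psh.
\item $\R^2$ carries the maximum norm. The constants $c,C>0$ in estimates may change from line to line.
\end{itemize}

\section{Elementary properties of models and Newton polygons}

\subsection{Models}
Let $P$ be a real polynomial. If an irreducible germ of a complex curve lies in $\partial D_P$, then so does its Zariski closure. Indeed, the polarization $\rho_P(Z,\bar Z')$ vanishes for $Z,Z'$ on the germ, hence for $Z,Z'$ on the closure. Thus a point of $\partial D_P$ which lies on a complex curve in $\partial D_P$ lies on an algebraic one.

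\begin{lemma}\label{lem:ft}
If $Q$ is a model, then $\partial D_Q$ is of finite type at every point.
\end{lemma}

\begin{proof}
Since $\partial D_Q$ is real analytic, it suffices to show that it contains no complex curve \cite{Dan93}. Otherwise it contains an algebraic curve, and $z$ is not constant on it. So there is a branch $(z(t),w(t))$, given by Laurent series, on which $z$ has a pole. Let $\mu>0$ be the least number such that $z_j=O(|t|^{-\mu a_j})$ for all $j$. The part of degree $-\mu\deg Q_0$ of $Q(z(t))$ is
$Q_0(c_1t^{-\mu a_1},\dots,c_nt^{-\mu a_n})$ with $c\neq0$. Each of its monomials involves both $t$ and $\bar t$. But $Q(z(t))=-\Re w(t)$ has no such monomials. Hence $Q_0$ has a null orbit, a contradiction.
\end{proof}

\subsection{Normalized coordinates}
Let $\rho$ be smooth near $0\in\C^3$, with $\rho(0)=0$ and $d\rho(0)=\Re dw$. Set the conjugate variables equal to zero in the Taylor series of $\rho$. The resulting series vanishes on a unique formal hypersurface $w=h(z)$. Replacing $w$ by $w+h(z)$, with $h$ truncated at degree $N$, gives the form \eqref{eq:norm}. The truncated $h$ depends continuously on $\rho$. The formal hypersurface is invariantly defined. Hence $F$ is unique to order $N$, up to a change of the coordinates $z$ and a positive factor.

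Assume that $\{\rho=0\}$ is pseudoconvex and of finite type $T<N$ at $0$. Then $\NP(F)$ meets both axes within distance $T$ of the origin. Let $\kappa$ be an edge with primitive normal $(\alpha,\beta)$, and let $d$ be the degree of $P=F_\kappa$ for this weight. Then
\begin{equation}\label{eq:approx}
\rho=\rho_P+O(\|Z\|^{d+1}),\qquad
\|Z\|=\max\{|x|^{1/\alpha},|y|^{1/\beta},|w|^{1/d}\}.
\end{equation}
The polynomial $P$ has no pure terms. It is psh, since $\partial D_P$ is a smooth limit of dilates of $\{\rho=0\}$.

If the point is semiregular, we may assume that the edge in the definition joins $(b,0)$ to $(0,a)$ with $a\le b$. We call $(a,b)$ the {\it intercepts}. For a function $q(x)$ we write $F^q(x,y)=F(x,y+q(x))$.

\begin{lemma}\label{lem:semi}
Let the point be semiregular with intercepts $(a,b)$, and use any normalized coordinates. Then $a=\ord F$. Moreover, $F$ vanishes to order $b$ along a smooth curve $\Gamma$ with the following property. If $\Gamma=\{y=q(x)\}$, then $\NP(F^q)$ has the single edge from $(b,0)$ to $(0,a)$, and the polynomial of this edge has no null orbit. The same holds if $q$ is truncated at degree $b$.
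\end{lemma}

\begin{proof}
Let $(x',y')$ be coordinates as in the definition and let $\Gamma=\{y'=0\}$. If $a=b$, a change of coordinates acts on the lowest term of $F$ through its linear part, and the claim is clear. Let $a<b$, and give $x$ and $\tilde y=y-q(x)$ the weights $1/b$ and $1/a$. Then $x'=c_1x$ and $y'=c_2\tilde y$ up to terms of higher weight, with $c_1c_2\ne0$. Truncating $q$ changes only terms of higher weight.
\end{proof}

\subsection{The choice of an edge}
A homogeneous polynomial $P$ on $\C^2$ is of {\it monomial type} if $P\circ\varphi$ is a polynomial in one monomial $x^iy^j$ and its conjugate, for some polynomial automorphism $\varphi$ commuting with the dilations. Then all terms $z^I\bar z^J$ of $P\circ\varphi$ have the same exponent $I+J$. Such a map $\varphi$ is linear if $\alpha=\beta=1$ and diagonal if $\alpha,\beta>1$. It has the form $(c_1x,c_2y+c_3x^\beta)$ if $\alpha=1<\beta$.

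\begin{lemma}\label{lem:edge}
Suppose that the point is not semiregular. Then there are normalized coordinates, given by a polynomial automorphism, and an edge $\kappa$ such that $F_\kappa$ has a null orbit and is not of monomial type.
\end{lemma}

\begin{proof}
The area of $\R_{\ge0}^2\setminus\NP(F)$ lies in $\frac12\N$ and is at most $T^2/2$. Compose $F$ with a polynomial automorphism of $\C^2$ fixing $0$ for which this area is maximal. Let $\kappa$ be any edge. If there are several edges, then $F_\kappa$ vanishes on a coordinate axis. If there is only one, then $F_\kappa$ has a null orbit by hypothesis.

Suppose that $F_\kappa$ is of monomial type. If $\alpha=\beta=1$ and $\kappa$ meets both axes, then $\NP(F\circ\varphi)$ is a proper subset of $\NP(F)$, contrary to maximality. In all other cases, after exchanging $x$ and $y$ if necessary, $\alpha=1$ and $F_\kappa$ is a function of $x^i(y-cx^\beta)^j$ with $c\ne0$ and $j\ge1$. Then $\kappa$ ends on the first axis. The substitution $y\mapsto y+cx^\beta$ moves exponents by nonnegative multiples of $(\beta,-1)$, within the quadrant. By convexity they stay in $\NP(F)$. Since $\kappa$ collapses to a point, the polygon becomes strictly smaller. This is again a contradiction.
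\end{proof}

\section{Localization of analytic discs}

\subsection{Barriers}
The first lemma is a weak form of Beurling's projection theorem.

\begin{lemma}\label{lem:circle}
For $0<\tau<1$ there is $\e>0$ with the following property. If $v\le0$ is subharmonic on $\D$ and $v(0)>-\e$, then $v>-1$ on some circle $|t|=s$ with $\tau<s<1$.
\end{lemma}

\begin{proof}
Write $-v=H+\int g(\cdot,\zeta)\,d\mu(\zeta)$, where $H\ge0$ is harmonic and $g\geq0$ is the Green function. We have $g(t,\zeta)\le g(|t|,|\zeta|)$ and
\[
\int_\tau^{(1+\tau)/2}g(s,|\zeta|)\,ds\le C(1-|\zeta|)\le Cg(0,\zeta).
\]
Together with Harnack's inequality, this gives
$\int_\tau^{(1+\tau)/2}\sup_{|t|=s}(-v)\,ds\le C\e$.
\end{proof}

A compact set is {\it B-regular} if every continuous function on it is a uniform limit of functions which are continuous and psh near it. We use two known facts (\cite{Cat84}, \cite{Sib87}). A compact subset of a smooth pseudoconvex hypersurface of finite type is B-regular. A compact set which is a countable union of B-regular compact sets is B-regular.

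\begin{lemma}\label{lem:barrier}
Let $W$ be a ball with center $q$, and let $\rho$ be continuous and psh near $\overline W$ with $\rho(q)=0$. Suppose that $\{\rho=0\}\cap\overline W$ is B-regular. For $0<\e<1$ there are $\eta>0$ and a continuous psh function
$\psi:\{\rho<\eta\}\cap W\to[-1,0]$ such that $\psi(q)>-\e$ and $\{\psi>-1\}\Subset W$.
\end{lemma}

\begin{proof}
Let $R$ be the radius of $W$. There are $\sigma>0$ and a continuous psh function $\phi$ near $\{|\rho|\le\sigma\}\cap\overline W$ which differs from $-2|Z-q|^2/R^2-\e/2$ by less than $\e/4$. Put $\eta=\e\sigma/8$. Let $\psi=\max\{\phi+2\rho/\sigma,-1\}$ where $-\sigma<\rho<\eta$, and $\psi=-1$ where $\rho\le-\sigma$.
\end{proof}

\subsection{Stability of the Kobayashi metric}

\begin{proposition}\label{prop:stab}
Let $Q$ be a model and $\Omega_\nu=\{\rho_\nu<0\}$, where the $\rho_\nu$ are continuous and tend to $\rho_Q$ locally uniformly on $\C^{n+1}$.
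\begin{enumerate}
\item[(i)] Let $E$ be bounded and $\tau<1$. For large $\nu$, the discs in $\Omega_\nu$ with center in $E$ are uniformly bounded on $\D_\tau$.
\item[(ii)] $K_{\Omega_\nu}\to K_{D_Q}$ uniformly on compact subsets of $D_Q\times\C^{n+1}$. The limit is continuous, and positive on nonzero vectors.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $\e$ from Lemma~\ref{lem:circle}. By Lemma~\ref{lem:ft}, we can apply Lemma~\ref{lem:barrier} to $\rho_{Q_0}$ and the unit ball $W$. Let $A(z,w)=(\lambda\bullet z,\lambda^dw)$, where $d=\deg Q_0$. If $\lambda$ is small and then $\nu$ is large, we have $A(E)\subset\{\psi>-\e\}$ and $A(\Omega_\nu)\cap W\subset\{\rho_{Q_0}<\eta\}$. Thus $\psi\circ A$, extended by $-1$, is psh on $\Omega_\nu$. By Lemma~\ref{lem:circle}, each disc with center in $E$ maps a circle of radius greater than $\tau$ into $A^{-1}(W)$. The maximum principle gives (i).

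(ii) Let $(Z_\nu,v_\nu)\to(Z,v)$ with $Z\in D_Q$. By (i), discs in $\Omega_\nu$ with centers $Z_\nu$ subconverge to a disc in $\overline{D_Q}$. This disc lies in $D_Q$ because $\rho_Q$ is psh. Conversely, a relatively compact disc in $D_Q$ and its small affine perturbations lie in $\Omega_\nu$ for large $\nu$. Hence $K_{\Omega_\nu}(Z_\nu;v_\nu)\to K_{D_Q}(Z;v)$. This implies local uniform convergence and continuity. Positivity follows from (i) and Cauchy's estimate.
\end{proof}

\section{Two metric criteria}

\subsection{Flats}
In a Gromov hyperbolic length space, quasi-geodesics with the same endpoints stay uniformly close \cite{Vai05}. Apply this to the two boundary paths between opposite corners of a square. It follows that such a space cannot contain quasi-isometric images of all the squares $[-L,L]^2$ with constants independent of $L$. We need a local form of this obstruction.

\begin{definition}
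A domain $D$ {\it has flats} if there is $C$ with the following property. For every large $L$ there are an open set $U\Subset D$ and a smooth map $\sigma:[-L,L]^2\to U$ such that
\begin{enumerate}
\item[(i)] $K_D(d\sigma(v))\le C|v|$;
\item[(ii)] every path in $\overline U$ from $\sigma(s)$ to $\sigma(s')$ has $K_D$-length at least $|s-s'|/C$;
\item[(iii)] every path in $\overline U$ from the image of $\sigma$ to $\partial U$ has $K_D$-length at least $L/C$.
\end{enumerate}
\end{definition}

These conditions make $\sigma$ a $C$-bi-Lipschitz map into $(D,k_D)$. Hence a domain with flats is not Gromov hyperbolic. The conditions involve only the values of $K_D$ over $\overline U$. So Proposition~\ref{prop:stab}, applied to $\Phi_\nu^{-1}(\Omega)$, gives the following.

\begin{lemma}\label{lem:inherit}
If $Q$ is a limit model of $\Omega$ and $D_Q$ has flats, then $\Omega$ has flats.
\end{lemma}

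\subsection{Contraction along the normals}

\begin{proposition}\label{prop:crit}
A smoothly bounded domain $\Omega$ is Gromov hyperbolic if there are constants $C,R_0$ and a small $\delta_0>0$ such that
\begin{enumerate}
\item[(a)] $|d\log\delta|\le CK_\Omega$ where $\delta\le\delta_0$;
\item[(b)] for every $R$ there is $A\geq1$ such that $k_\Omega(p_\delta,q_\delta)\le R$ and $A\delta\le\delta'\le\delta_0$ imply $k_\Omega(p_{\delta'},q_{\delta'})\le R_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following criterion \cite[Proposition 3.1]{Bow14}. Suppose that any two vertices $x,y$ of a connected graph lie in a chosen connected subgraph $\mathcal L(x,y)$. Suppose that, for a constant $C$, $\mathcal L(x,y)$ always lies in the $C$-neighborhood of $\mathcal L(x,z)\cup\mathcal L(z,y)$, and has diameter at most $C$ when $x,y$ are equal or adjacent. Then the graph is Gromov hyperbolic.

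Increase $R_0$ so that it exceeds the diameter of $\{\delta\ge\delta_0\}$. Take the points of depth at most $\delta_0$ as vertices, and join those at distance at most $R_0$. This graph is quasi-isometric to $\Omega$. For $p,q\in\partial\Omega$, let $\ell(p,q)$ be the least $\delta\in[0,\delta_0]$ such that $k_\Omega(p_\tau,q_\tau)\le R_0$ for $\delta<\tau\le\delta_0$. For $x=p_\delta$ and $y=q_\eta$ put $\lambda(x,y)=\max\{\delta,\eta,\ell(p,q)\}$. Condition (b) with $R=2R_0$ gives
\[
\lambda(x,y)\le A\mu,\qquad \mu=\max\{\lambda(x,z),\lambda(z,y)\}.
\]
Let $\mathcal L(x,y)$ be spanned by the two normal segments from $x$ and $y$ to the depth $\lambda(x,y)$. It is connected. Recall that $k_\Omega(p_\delta,p_\tau)\le C|\log(\delta/\tau)|$.

Let $p_\tau\in\mathcal L(x,y)$, and let $z$ lie on the normal at $o\in\partial\Omega$. If $\tau\le\lambda(x,z)$, then $p_\tau\in\mathcal L(x,z)$. Otherwise $k_\Omega(p_\tau,o_\tau)\le R_0$. In that case either $o_\tau\in\mathcal L(z,y)$, or $\mu<\tau\le A\mu$ and $o_\tau$ is at bounded distance from $o_\mu\in\mathcal L(x,z)\cup\mathcal L(z,y)$. The points $q_\tau$ are treated in the same way.

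Finally, let $x,y$ be equal or adjacent. By (a), $\delta$ and $\eta$ are comparable, so $k_\Omega(p_\delta,q_\delta)$ is bounded. By (b), $\lambda(x,y)\le C\delta$. Hence $\mathcal L(x,y)$ has bounded diameter.
\end{proof}

\section{Homogeneous polynomials with a null orbit}

Throughout this section, $P\not\equiv0$ is a psh polynomial on $\C^2$ without pure terms, homogeneous of degree $d$ for coprime weights $(\alpha,\beta)$. We assume that $P$ has a null orbit and is not of monomial type. We say that $P$ has {\it rank one} if the determinant of its complex Hessian vanishes identically, and {\it rank two} otherwise.

\subsection{The case of rank one}

\begin{lemma}\label{lem:rank1}
If $P$ has rank one, then $P=s_1\circ h$, where $h$ is a homogeneous holomorphic polynomial and $s_1$ is a model on $\C$. Every component of the smooth curve $X=\{h=1\}$ is a hyperbolic Riemann surface.
\end{lemma}

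\begin{proof}
We use the theorem of Gordan and Noether \cite[Section 1.2]{Sch00}: polynomials over a field which generate an extension of transcendence degree one are polynomials in a single polynomial.

Regard $\zeta=\bar z$ as independent of $z$, and let $L=\C(\zeta)$. The polynomials $p_i=\partial P/\partial\zeta_i\in L[z]$ have zero Jacobian and are not both constant. Hence $p_i=a_i(g)$ with $g\in L[z]$ and $a_i\in L[T]$. Fix a monomial order, and normalize $g$ to have no constant term and leading coefficient $1$. Then $g_i=\partial g/\partial\zeta_i$ has no constant term, and its monomials are lower than the leading monomial $M$ of $g$. The identity $\partial p_1/\partial\zeta_2=\partial p_2/\partial\zeta_1$ gives
\[
a_1'(g)\,g_2-a_2'(g)\,g_1\in L[g].
\]
An expansion $\sum r_jg^j$ in which all monomials of the $r_j$ are lower than $M$ is unique, since the leading monomials of its terms are distinct. Write $a_i'=\sum_ja_{ij}T^j$. Then $a_{1j}g_2-a_{2j}g_1$ lies in $L$ for each $j$, and hence is zero.

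If $g_1=g_2=0$, then $g\in\C[z]$, and the field $g_y\partial_x-g_x\partial_y$ annihilates $p_1$ and $p_2$. Otherwise all the vectors $(a_{1j},a_{2j})$ lie on one line in $L^2$. Then $\lambda_1p_1+\lambda_2p_2$ is independent of $z$ for some nonzero $\lambda\in\C[\zeta]^2$, and we conjugate this relation. In both cases we get a nonzero holomorphic polynomial vector field $V$ such that $VP$ is holomorphic. Since $P$ has no pure terms, $VP=0$.

The coefficients of $P$ as a polynomial in $\zeta$ are homogeneous and are annihilated by $V$. So they are polynomials in a single $h\in\C[z]$ with $h(0)=0$. Comparing highest and lowest degrees shows that $h$ is homogeneous, say of degree $E$. Since $P$ is real, $P=s_1\circ h$. Here $s_1$ is homogeneous, subharmonic, nonzero and without pure terms, so it is a model.

The space of orbits is $\PP^1$. Let $k\ge1$ be the number of orbits on which $h$ vanishes. The quotient of $X$ by the $E$-th roots of unity is $\PP^1$ minus $k$ points. In particular, the components of $X$ are isomorphic. Stabilizers occur only on the two axes, where they have orders $\alpha$ and $\beta$. Thus
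\[
\chi(X)/E=2-k-\epsilon_1(1-1/\alpha)-\epsilon_2(1-1/\beta),
\]
where $\epsilon_i=0$ if $h$ vanishes on the $i$-th axis and $\epsilon_i=1$ otherwise.

Suppose that $\chi(X)\ge0$, so that $k\le2$. If $\alpha,\beta>1$, then $h$ vanishes only on axes. If $\alpha=1<\beta$, then $h$ is a constant times $x^i(y-cx^\beta)^j$, and the case $\beta=1<\alpha$ is symmetric. If $\alpha=\beta=1$, then $h$ has at most two distinct linear factors. In each case $P$ is of monomial type. Hence $\chi(X)<0$.
\end{proof}

\subsection{A chart at infinity}
After exchanging $x$ and $y$ if necessary, we fix a null orbit $\Gamma$ through a point $(1,c)$. Write
\[
P(t\bullet(1,c+v))=\sum_{j\ge m}P_j(t,v),\qquad P_m\not\equiv0,\quad m\ge1,
\]
where $P_j$ is homogeneous of degree $d$ in $(t,\bar t)$ and of degree $j$ in $(v,\bar v)$. The polynomial $P_m$ is psh, as one sees by dilating $v$. The subharmonic function $\zeta\mapsto P_m(ue^{-m\zeta},e^{d\zeta})$ is independent of $\Re\zeta$ and periodic in $\Im\zeta$. So it is constant, equal to $s(u):=P_m(u,1)$. The polynomial $s$ is nonzero and subharmonic, and it has no pure terms. Hence $s_{u\bar u}>0$ on a dense open set.

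For $\xi,u\ne0$ define
\[
\pi(\xi,u)=(u\xi^{-m})\bullet(1,c+\xi^d),\qquad \Pi(\xi,u,w)=(\pi(\xi,u),w).
\]
In polar coordinates $\xi=\tau e^{i\theta}$ we have
\begin{equation}\label{eq:hat}
\hat P:=P\circ\pi=s(u)+\sum_{j>m}\tau^{d(j-m)}P_j(ue^{-im\theta},e^{id\theta}).
\end{equation}
Thus $\hat P$ and $\hat\rho=\Re w+\hat P$ extend across $\xi=0$ as continuous psh functions.

The map $\pi$ is a local biholomorphism. For small $|\xi|$, its fibers are the orbits of the finite group $\Lambda$ of maps
\[
(\xi,u)\mapsto(\omega\xi,\zeta\omega^mu),\qquad \zeta^\alpha=1,\quad\omega^d=\zeta^{-\beta},
\]
where $\zeta=1$ if $c\ne0$. For a set $W$ in $(\xi,u,w)$-space, put $W^*=W\setminus\{\xi=0\}$. If $W$ is a small ball centered at $(0,u_0,w_0)$ with $u_0\ne0$, then $\Pi:W^*\to\Pi(W^*)$ is a covering whose deck transformations are rotations of $\xi$.

\begin{lemma}\label{lem:H}
There is a homogeneous holomorphic polynomial $H$ of some degree $E$, vanishing on $\Gamma$, such that
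\begin{equation}\label{eq:H}
H\circ\pi=c_1u^E(1+O(\xi)),\qquad c_1\ne0.
\end{equation}
If $P$ has rank one, we can take $H=h$. If $P$ has rank two, we can take $H$ divisible by $x$.
\end{lemma}

\begin{proof}
In rank one, $h(t\bullet(1,c+v))=c_1t^Ev^\mu(1+O(v))$ with $\mu\geq1$, and $m=\mu d/E$. This gives \eqref{eq:H}.

In rank two, let $g$ be the irreducible equation of $\Gamma$, namely $y$ or $y^\alpha-c^\alpha x^\beta$, and let $e$ be its weighted degree. Choose a graded complement $\mathcal V$ of the ideal $(g)$ in $\C[z]$. Write $P=\sum g^j\bar g^kR_{jk}$ with $R_{jk}\in\mathcal V\otimes\overline{\mathcal V}$. A nonzero element of $\mathcal V\otimes\overline{\mathcal V}$ does not vanish identically on $\Gamma$. Therefore $m=\min\{j+k:R_{jk}\ne0\}$, and $d\ge me$. Equality would make $P$ a polynomial in $g$ and $\bar g$, which has rank one. So $d>me$, and $H=x^{d-me}g^{m\alpha}$ satisfies \eqref{eq:H} with $E=d\alpha$.
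\end{proof}

\begin{lemma}\label{lem:Breg}
Let $P$ have rank two. There is $u_0\ne0$ with $s_{u\bar u}(u_0)>0$ such that $\{\hat\rho=0\}\cap\overline W$ is B-regular for all small balls $W$ centered at $(0,u_0,-s(u_0))$.
\end{lemma}

\begin{proof}
Take round discs $B'\Subset B\Subset\{u\ne0,\ s_{u\bar u}>0\}$. For small $\tau_0$ we have $\hat P_{u\bar u}>0$ on $\mathcal R=\{0<|\xi|<\tau_0\}\times B$. By \eqref{eq:hat}, the function $V=-\hat P_{\xi\bar u}/\hat P_{u\bar u}$ is bounded and is smooth in $(\tau,\theta,u)$ up to $\tau=0$. We lift paths in the $\xi$-plane by solving $du=V\,d\xi$. If $\tau_0$ is small, lifts of paths of length at most $10\tau_0$ which start with $u\in B'$ stay in $\mathcal R$.

Let $\mathcal N\subset\mathcal R$ be the set of points over which $\{\hat\rho=0\}$ contains a germ of a complex curve. By Section~2.1, each point of $\mathcal N$ lies on a closed complex curve in $\mathcal R$ along which $\hat P$ is harmonic, namely the preimage of an algebraic curve. The tangents of this curve lie in the kernel of the complex Hessian of $\hat P$. So the determinant $J$ of this Hessian vanishes on the curve, and $du=V\,d\xi$ on each of its branches. By closedness and the uniqueness of solutions, a lift which starts on the curve remains on it. Thus $J=0$ on $\mathcal N$, and $\mathcal N$ is invariant under lifts.

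Suppose that every point $(0,u)$, $u\in B'$, is a limit of points $(\xi_k,u_k)\in\mathcal N$. Fix $\tau e^{i\theta}$ with $0<\tau<\tau_0$. Move $\xi_k$ along a circle to the ray of angle $\theta$, and then along this ray to $\tau e^{i\theta}$. The endpoints of the lifts tend to $(\tau e^{i\theta},\phi_{\tau,\theta}(u))$, where $\phi_{\tau,\theta}$ is the flow of $du/d\tau=e^{i\theta}V$ from time $0$. So $J$ vanishes at these points. They fill an open set as $\tau,\theta,u$ vary, which contradicts rank two.

Hence some $(0,u_0)$, $u_0\in B'$, has a neighborhood disjoint from $\mathcal N$. Put $S=\{\hat\rho=0\}\cap\overline W$ with $W$ small. Each set $S\cap\{|\xi|\ge1/j\}$ lies in a real analytic pseudoconvex hypersurface without complex curves, so it is B-regular. The set $S\cap\{\xi=0\}$ lies in a strictly pseudoconvex hypersurface of $\{0\}\times\C^2$, so it is B-regular too. Their union is $S$.
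\end{proof}

\subsection{Confinement of discs}
In rank two we fix $u_0$ as in Lemma~\ref{lem:Breg}. In rank one we fix any $u_0\ne0$ with $s_{u\bar u}(u_0)>0$. Put $w_0=-s(u_0)$ and $q=(0,u_0,w_0)$.

\begin{proposition}\label{prop:conf}
For every small ball $W$ centered at $q$ there is a neighborhood $V\subset W$ of $q$ such that every disc $f$ in $D_P$ with center in $\Pi(V^*)$ satisfies $f(\D_{1/2})\subset\Pi(W^*)$.
\end{proposition}

\begin{proof}
Let $H_0=c_1u_0^E\neq0$, write $f=(z,w)$, and let $\|z\|=\|(z,0)\|$. We claim that for each small $\eta>0$ we can choose $V$ so that
\begin{equation}\label{eq:conf}
|H(z)-H_0|<\eta,\qquad|w-w_0|<\eta,\qquad\|z\|>1/\eta\qquad\text{on }\D_{1/2}.
\end{equation}

{\it Rank two.} Choose a ball $W_1$ centered at $q$ so small that the first two inequalities, as well as $|x|>\eta^{-\alpha}$, hold on $\Pi(W_1^*)$. Take $\e$ from Lemma~\ref{lem:circle} for the radius $1/2$, and $\psi$ from Lemma~\ref{lem:barrier} for $\hat\rho$ and $W_1$. By taking a maximum, make $\psi$ invariant under the deck transformations. For $\lambda>0$, the function
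\[
\psi_\lambda=\max\{\psi+\lambda\log|\xi|,-1\}
\]
equals $-1$ outside a compact subset of $W_1^*$. So it descends by $\Pi$, and extends by $-1$ to a nonpositive psh function on $D_P$.

Let $V=\{\psi>-\e\}$. If $f(0)\in\Pi(V^*)$, then $\psi_\lambda(f(0))>-\e$ for small $\lambda$. Hence $f$ maps some circle of radius greater than $1/2$ into $\Pi(W_1^*)$. By the maximum principle, the first two inequalities in \eqref{eq:conf} hold inside this circle. In particular $H(z)\ne0$ there, so $x\ne0$. The maximum principle for $1/x$ gives the third inequality.

{\it Rank one.} The map $(h(z),w)$ is a disc in $D_{s_1}\subset\C^2$ with center near the boundary point $(H_0,w_0)$. By Lemmas~\ref{lem:ft}, \ref{lem:circle}, \ref{lem:barrier} and the maximum principle, the first two inequalities hold on $\D_{3/4}$ if $V$ is small. Then $h(z)^{-1/E}\bullet z$ maps $\D_{3/4}$ into $X$. Its value at $0$ leaves every compact subset of $X$ as $V$ shrinks. By Lemma~\ref{lem:rank1}, $X$ is complete hyperbolic, so the same is true of the whole image of $\D_{1/2}$. This proves \eqref{eq:conf}.

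Now let $\eta$ be small. By \eqref{eq:conf}, the point $\|z\|^{-1}\bullet z$ is close to one of the finitely many orbits in $\{H=0\}$. Since $\D_{1/2}$ is connected, this orbit is $\Gamma$. Therefore $z=\pi(\xi,u)$ with $\xi$ small, and $u^E$ is close to $u_0^E$ by \eqref{eq:H}. So $f(\D_{1/2})$ lies in the union of the sets $\Pi(W_\omega^*)$, $\omega^E=1$, where $W_\omega$ is the translate of $W$ with center $(0,\omega u_0,w_0)$. By the description of $\Lambda$, any two of these open sets are equal or disjoint. The proposition follows by connectedness.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

Theorem~\ref{thm:A} is contained in the following statement.

\begin{proposition}\label{prop:flats}
Let $D\subset\C^3$ be a domain of finite type, or $D=D_Q$ for a model $Q$. If some point of $\partial D$ is not semiregular, then $D$ has flats.
\end{proposition}

\begin{proof}
{\it Step 1. Dilation.} Use the coordinates of Lemma~\ref{lem:edge} at this point, and let $P=F_\kappa$. Section~5 applies to $P$. Let $D^\e$ be the preimage of $D$ under $(z,w)\mapsto(\e\bullet z,\e^dw)$, and put $\vartheta=1/(2d+2)$. By \eqref{eq:approx}, $D^\e$ has a defining function $\rho^\e$ with
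\begin{equation}\label{eq:err}
|\rho^\e-\rho_P|\le\eta_\e:=C\e^{1/2}\qquad\text{where }\|Z\|\le\e^{-\vartheta}.
\end{equation}
Moreover, discs in $D^\e$ with center in a fixed bounded set satisfy
\begin{equation}\label{eq:glob}
\|f\|\le C/\e\qquad\text{on }\overline{\D}_{1/2}.
\end{equation}
This is clear if $D$ is bounded. For $D_Q$ it follows from Proposition~\ref{prop:stab}(i).

{\it Step 2. A product domain.} Write $s(u)=s(u_0)+\Re b(u)+\tilde s(u)$, where $b$ is a holomorphic quadratic polynomial with $b(u_0)=0$. We can arrange that $\tilde s$ is convex and $\tilde s\ge c|u-u_0|^2$ on a round disc $B$ about $u_0$. Put
\[
S=\{(u,w)\in B\times\C:\Re w+s(u)<0\},\qquad \omega=w-w_0+b(u).
\]
In the coordinates $(u,\omega)$, the domain $S$ is convex and $\Re\omega<-c|u-u_0|^2$ on it. So $S$ is complete hyperbolic and $K_S$ is continuous. Let $\mathcal Y=\{0<|\xi|<1\}\times S$. The functions $\log\log(1/|\xi|)$ and $\log|\omega|$ are $2$-Lipschitz for $k_{\mathcal Y}$.

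Fix a small ball $W$ centered at $q$ on which $|\xi|<1$ and $u\in B$. Take $V$ from Proposition~\ref{prop:conf}. Given $L$, we will choose $\delta$ small, then $M$ large, and then $\e$ small. Let $S_L$ be the $k_S$-ball of radius $L$ about $(u_0,w_0-\delta)$, and define
\begin{gather*}
U_0=\{\xi:|\log\log(1/|\xi|)-M|<2L\}\times S_L,\\
\sigma_0(a_1,a_2)=\bigl(\exp(-e^{M+a_1}),\,u_0,\,w_0-\delta e^{a_2}\bigr),\qquad |a_1|,|a_2|\le L.
\end{gather*}
On $S_L$ we have $|\omega|\le\delta e^{2L}$. So $\overline{S_L}$ is a compact subset of $S$ which shrinks to $(u_0,w_0)$ as $\delta\to0$. By \eqref{eq:hat}, for small $\delta$ and large $M$ we have $U_0\Subset V^*\cap\{\hat\rho<0\}$. Put $U=\Pi(U_0)$ and $\sigma=\Pi\circ\sigma_0$. Then $U\Subset D^\e$ for small $\e$.

{\it Step 3. The lower bound.} We claim that
\begin{equation}\label{eq:low}
\Pi^*K_{D^\e}\ge c_0K_{\mathcal Y}\qquad\text{on }\overline{U_0},
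\end{equation}
where $c_0>0$ depends only on $d$.

Let $f$ be a disc in $D^\e$ with center in $\overline U$. The function $\mu(\tau)=\max_{|t|=\tau}\log\|f(t)\|$ is increasing and convex in $\log\tau$. Let $\tau_1$ be the largest radius in $(0,1/2]$ with $\mu(\tau_1)\le\vartheta\log(1/\e)$. By \eqref{eq:err}, $f-(0,\eta_\e)$ maps $\D_{\tau_1}$ into $D_P$. Its center lies in $\Pi(V^*)$ if $\e$ is small. By Proposition~\ref{prop:conf}, it lifts to $W^*$ on $\D_{\tau_1/2}$. Let $(\xi,u,w)$ be the corresponding lift of $f$. Harnack's inequality for $\log(1/|\xi|)$ gives
\begin{equation}\label{eq:harn}
|\xi(0)|^3\le|\xi(t)|\le|\xi(0)|^{1/3},\qquad|t|\le\tau_1/4.
\end{equation}
The left inequality shows that $\mu(\tau_1/4)\le C_U$, a constant independent of $\e$ and $f$. If $\tau_1<1/2$, then $\mu(\tau_1)=\vartheta\log(1/\e)$. Convexity and \eqref{eq:glob} then give
\[
\frac{\vartheta\log(1/\e)-C_U}{\log4}\le\frac{\log(C/\e)}{\log(1/(2\tau_1))}.
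\]
Hence, for small $\e$, we always have $\tau_1\ge\tau_*:=\frac12\,4^{-2/\vartheta}$.

By \eqref{eq:hat} and the right inequality in \eqref{eq:harn}, we have $\Re w+s(u)<\eta$ on $\D_{\tau_*/4}$, where $\eta=\eta_\e+C|\xi(0)|^{1/3}$. So $(\xi,u,w-\eta)$ maps $\D_{\tau_*/4}$ into $\mathcal Y$. For large $M$ and small $\e$, the number $\eta$ is so small that translation by $\eta$ changes $K_S$ over $\overline{S_L}$ by a factor of at most $2$. This proves \eqref{eq:low} with $c_0=\tau_*/8$.

{\it Step 4. Conclusion.} Paths in $\overline U$ lift to $\overline{U_0}$. The set $U_0$ and the two Lipschitz functions of Step~2 are invariant under the deck transformations. The image of $\sigma_0$ is at $k_{\mathcal Y}$-distance at least $L/2$ from $\partial U_0$. So \eqref{eq:low} gives conditions (ii) and (iii) in the definition of flats, with $C=2/c_0$.

For $v\in\R^2$ with $|v|=1$, replace $e^{a_j}$ by $e^{a_j}(1+v_jt/2)$, $t\in\D$, in the formula for $\sigma$. If $M$ is large, all these discs lie in a compact subset of $D_P$. Hence they lie in $D^\e$ for small $\e$, and $K_{D^\e}(d\sigma(v))\le2$. This is condition (i). Since $D^\e$ is biholomorphic to $D$, the proof is complete.
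\end{proof}

\section{Proof of Theorem~\ref{thm:B}}

The implication (i)$\Rightarrow$(ii) follows from Proposition~\ref{prop:flats} and Lemma~\ref{lem:inherit}.

\subsection{Construction of a convergent scaling}
Assume (ii), and let $(p_\nu,\delta_\nu)$ be given. We pass to subsequences freely. We approach the scale $\delta_\nu$ in stages.

At each stage we have maps $\Phi_\nu$ of the form \eqref{eq:scal}, with a parameter $\lambda_\nu\leq1$ in place of $\delta_\nu$, such that $\delta_\nu/\lambda_\nu\to0$. The functions $\rho_\nu=\lambda_\nu^{-1}r\circ\Phi_\nu$ satisfy $d\rho_\nu(0)=\Re dw$ and converge smoothly to a function $\rho$. The hypersurface $\{\rho=0\}$ is semiregular at $0$, say with intercepts $(a,b)$. At the first stage, $\lambda_\nu=1$ and the $\Phi_\nu$ are rigid motions.

Give $x$ and $y$ the weights $1/b$ and $1/a$. By Section~2.2 and Lemma~\ref{lem:semi}, we may compose $\Phi_\nu$ with polynomial maps so that the following holds. The functions $F_\nu=\rho_\nu(\cdot,0)$ have no pure terms of degree at most $b$, and
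\[
F_\nu\to F=P+(\text{terms of weight}>1),
\]
where $P$ has weight $1$ and no null orbit. For a smooth function $G(z)$ with Taylor coefficients $c_{\mathfrak m}$, put
\[
\eta(G)=\max\bigl\{|c_{\mathfrak m}|^{1/(1-\operatorname{wt}\mathfrak m)}:\mathfrak m\text{ a monomial of weight}<1\bigr\}.
\]
Let $G_\mu=\mu^{-1}G(\mu^{1/b}x,\mu^{1/a}y)$. Then $\eta(G_\mu)=\eta(G)/\mu$.

Consider the polynomials $q=\sum_{1\le j<b/a}q_jx^j$ with $|q_j|\le1$. Let $q_\nu$ minimize $\eta(F_\nu^q)$ among them, and let $\eta_\nu$ be the minimum. Then $\eta_\nu\le\eta(F_\nu)\to0$. If $q\ne0$ has order $j$, then $F^q(x,0)$ begins with the nonzero term $P(0,q_jx^j)$, of degree $ja<b$. Thus $\eta(F^q)>0$. It follows that $q_\nu\to0$.

Let $\mu_\nu\to0$ be positive numbers with $\eta_\nu=O(\mu_\nu)$. Compose $\Phi_\nu$ with $y\mapsto y+q_\nu(x)$ and with
$(x,y,w)\mapsto(\mu_\nu^{1/b}x,\mu_\nu^{1/a}y,\mu_\nu w)$.
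By Taylor's formula, the rescaled defining functions subconverge in $C^\infty_{\rm loc}(\C^3)$ to $\rho_Q$, where
\[
Q=\lim\,(F_\nu^{q_\nu})_{\mu_\nu}=P+(\text{terms of weight}<1).
\]
The polynomial $Q$ has no pure terms, and it is psh by pseudoconvexity. So we have a convergent scaling along $(p_\nu,\lambda_\nu\mu_\nu)$.

If $\eta_\nu=O(\delta_\nu/\lambda_\nu)$ along a subsequence, we take $\mu_\nu=\delta_\nu/\lambda_\nu$ and are done. Otherwise we take $\mu_\nu=\eta_\nu$. Then $\eta(Q)=1$ and $\delta_\nu/(\lambda_\nu\mu_\nu)\to0$. By (ii), $\partial D_Q$ is semiregular at $0$, with some intercepts $(a',b')$. Thus we have reached a new stage. We claim that $(a',b')<(a,b)$ in the lexicographic order. This forces the process to stop, and proves (iii).

Since $P(0,y)\not\equiv0$, we have $a'=\ord Q\le a$. If $a=b$, then $\eta(Q)=1$ gives $a'<a$. It remains to exclude the case $a'=a<b\le b'$. In this case the curve $\Gamma$ of Lemma~\ref{lem:semi} for $Q$ is not tangent to the $y$-axis, because $Q(0,y)$ has order $a$. So $\Gamma=\{y=q(x)\}$, and $\eta(Q^q)=0$ since $b'\ge b$. This remains true if we discard the terms of $q$ of degree at least $b/a$. The polynomials
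\[
\tilde q_\nu(x)=q_\nu(x)+\mu_\nu^{1/a}q(\mu_\nu^{-1/b}x)
\]
then tend to $0$, so they compete in the definition of $\eta_\nu$. But
$\eta(F_\nu^{\tilde q_\nu})/\eta_\nu\to\eta(Q^q)=0$. This contradicts minimality. \qed

\subsection{From scalings to Gromov hyperbolicity}
Here $n$ is arbitrary. Let $\pi_{\delta'}$ be the projection $p_\delta\mapsto p_{\delta'}$ along the normals.

\begin{lemma}\label{lem:contr}
Let $\Omega$ be of finite type. Let $\Sigma\subset\partial\Omega$ be a compact set such that {\rm(iii)} holds for sequences with $p_\nu\in\Sigma$. Then there are $c,C,\delta_0>0$ such that
\[
|d\log\delta(v)|\le CK_\Omega(v),\qquad
K_\Omega(d\pi_{\delta'}v)\le C(\delta/\delta')^cK_\Omega(v)
\]
for all $p\in\Sigma$, $\delta\le\delta'\le\delta_0$ and all vectors $v$ at $p_\delta$.
\end{lemma}

\begin{proof}
Consider a scaling which converges to a model $Q$. Note that $\Phi_\nu(0,-1)=(p_\nu)_{\delta_\nu}$. On compact subsets of $D_Q$ the maps $\Phi_\nu$ are bounded. Every limit takes values in $\partial\Omega$, so it is constant by finite type. Hence $\Phi_\nu-p_\nu\to0$ on $D_Q$.

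Let $e_1,\dots,e_{n+1}$ be the standard basis. At the images of a compact subset of $D_Q$ we have $r\le-c\delta_\nu$, and $\partial r(U_\nu e_j)\to0$ for $j\le n$. Affine discs show that $K_\Omega(\delta_\nu U_\nu e_j)\to0$ there. By Proposition~\ref{prop:stab}, the holomorphic vector fields $\Phi_\nu^*(\delta_\nu U_\nu e_j)$, $j\le n$, tend to $0$ on $D_Q$. Also $\Phi_\nu^*(\delta_\nu U_\nu e_{n+1})=e_{n+1}$. Expanding $\nabla r$ in the basis $U_\nu e_j$, we obtain
\[
\Phi_\nu^*(\delta_\nu\nabla r)\longrightarrow\partial/\partial(\Re w)\qquad\text{in }C^1_{\rm loc}(D_Q).
\]
Consequently $\Phi_\nu^{-1}\circ\pi_{A\delta_\nu}\circ\Phi_\nu$ converges to
\[
(z,w)\mapsto(z,\,-A-Q(z)+i\Im w)
\]
in $C^1$ near $(0,-1)$, locally uniformly in $A\ge1$. The differential of this map does not depend on $A$. On the other hand, $K_{D_Q}((0,-A);\cdot)\to0$ as $A\to\infty$, because $D_Q$ contains larger and larger balls about $(0,-A)$.

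Now we argue by contradiction along sequences, using the hypothesis and Proposition~\ref{prop:stab}(ii). This gives the first inequality. It also gives constants $A_0,C,\delta_0$ such that the following holds at each $p_\delta$ with $p\in\Sigma$ and $\delta\le\delta_0$:
\begin{itemize}
\item for some $A\in[2,A_0]$, $K_\Omega(d\pi_{A\delta}v)\le\frac12K_\Omega(v)$ for all $v$;
\item for every $A\in[1,A_0]$, $K_\Omega(d\pi_{A\delta}v)\le CK_\Omega(v)$ for all $v$.
\end{itemize}
Iterate the first statement as long as the depth does not exceed $\delta'$, and then apply the second once. This gives the second inequality.
\end{proof}

Assume (iii) and take $\Sigma=\partial\Omega$. Then condition (a) of Proposition~\ref{prop:crit} holds. A path of length at most $R+1$ from $p_\delta$ to $q_\delta$ stays at depth at most $e^{C(R+1)}\delta$. If $\delta'/\delta$ is large, its image under $\pi_{\delta'}$ has length at most $1$. This is condition (b). Hence $\Omega$ is Gromov hyperbolic, and Theorem~\ref{thm:B} is proved. \qed

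\subsection{The case of type $4$}

\begin{proof}[Proof of Corollary~\ref{cor:4}]
A pseudoconvex point of finite type in $\C^3$ is semiregular if its Levi form is nonzero or its type is $4$ \cite[Section 12 and Corollary 14.3]{Kam21}. So the process of Section~7.1 starts, with $a=2$ or $a=b=4$. Afterwards it uses (ii) only at the origin of the successive models $Q$. We saw that $\ord Q\le a$, with strict inequality if $a=b$, and this did not use the semiregularity of $Q$. The order of a psh polynomial without pure terms is even. Hence each $Q$ has order $2$. Its Levi form at the origin is nonzero, so it is semiregular there by Lemma~\ref{lem:ft}. Thus (iii) holds.
\end{proof}

\section{The case of dimension four}

We prove Theorem~\ref{thm:C}. Write $\Omega=\Omega_h$ and $X=\{h=1\}\subset\C^3$. A morphism $\C\to\PP^2\setminus Y$ is given by a polynomial map $\gamma$ such that $h\circ\gamma$ has no zeros, and so is constant. Thus the condition in the theorem says that $X$ contains a nonconstant polynomial curve.

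Let $G(z)=(h(z),z^{\otimes N})$ and $\Psi(z,w)=(G(z),w)$. Then $\Psi$ maps $\Omega$ into a unit ball, and $(1-|\Psi|^2)/\delta$ is smooth and positive near $\partial\Omega$. The Schwarz lemma for the ball gives condition (a) of Proposition~\ref{prop:crit}. It also gives
\begin{equation}\label{eq:ball}
\tfrac12|\Psi(x)-\Psi(y)|^2\le|1-\langle\Psi(y),\Psi(x)\rangle|\le Ce^{2k_\Omega(x,y)}\delta(x),\qquad x,y\in\Omega.
\end{equation}

\subsection{Surfaces with a polynomial curve}
Assume that $\gamma:\C\to X$ is a polynomial curve of degree $k\ge1$. Put
\[
E(z,z')=|h(z)-h(z')|+|z-z'|(|z|+|z'|)^{N-1}.
\]

\begin{lemma}\label{lem:chain}
There is $C$ with the following property. If $\tau$ is small and $E(z,z')\le\tau$, then $z$ and $z'$ are at Kobayashi distance at most $C$ in a component of
$\mathcal B=\{\zeta:|G(\zeta)-G(z)|<C\tau\}$.
\end{lemma}

\begin{proof}
Dilate by $\tau^{-1/N}$ and put $\eta=\tau^{1-d/N}$. Then $|h(z)-h(z')|\le\eta$ and $|z-z'|(|z|+|z'|)^{N-1}\le1$. It suffices to join $z$ and $z'$ by a chain of discs of bounded length on which
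\[
|h(\zeta)-h(z)|\le C\eta,\qquad|\zeta-z|(|\zeta|+|z|)^{N-1}\le C.
\]
Off the origin, $h$ is a homogeneous submersion, so it can be used as a local coordinate. This gives $c>0$ with the following property.
\begin{enumerate}
\item[$(*)$] If $|a'-a|\le c|a|$, there is a disc $f$ with $f(0)=a$, $f(1/2)=a'$, $|f-a|\le C|a'-a|$ and $|h\circ f-h(a)|\le2|h(a')-h(a)|$.
\end{enumerate}
This settles the case where $|z|$ or $|z'|$ exceeds a large constant $A_0$. So let $|z|,|z'|\le A_0$.

The map $\gamma_\lambda(t)=\lambda^k\gamma(t/\lambda)$ is polynomial in $(\lambda,t)$, and $h\circ\gamma_\lambda=\lambda^{kd}$. Only $\lambda$ in a fixed bounded set will occur. Fix $T>0$ with $|\gamma_\lambda(T)|\ge1$ for all such $\lambda$. We claim that, if $\lambda^{kd}=h(z)$, then $z$ is joined to $\gamma_\lambda(T)$ by a chain of bounded length within a bounded part of the fiber $\{h=h(z)\}$.

The fibers of $h$ on $\C^3\setminus\{0\}$ are connected, because $Y$ and the projective closure of $X$ are smooth and connected. A path in one fiber can be moved to nearby fibers. So the claim holds for $|z|=1$ by compactness. For $0<|z|\le A_0$, dilation of this case joins $z$ to $\gamma_\lambda(|z|^{1/k}T)$, and we continue along $\gamma_\lambda$. For $z=0$ we use $\gamma_0$ alone. This proves the claim.

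Finally, choose roots $\lambda$ of $h(z)$ and $\lambda'$ of $h(z')$ with $|\lambda-\lambda'|\le C\eta^{1/kd}$. For small $\tau$, $(*)$ joins $\gamma_\lambda(T)$ to $\gamma_{\lambda'}(T)$.
\end{proof}

We now verify condition (b) of Proposition~\ref{prop:crit}. Let $k_\Omega(p_\delta,q_\delta)\le R$ and $A\delta\le\delta'\le\delta_0$. Constants written $C_R$ may depend on $R$; the others do not. Join the two points by a path of length at most $R+1$. By \eqref{eq:ball}, $\Psi$ varies by at most $C_R\delta^{1/2}$ along it.

Suppose first that $|w(p)|\le2/3$. For large $A$ the path lies over $\Sigma=\partial\Omega\cap\{|w|\le3/4\}$. The points of $\Sigma$ are strictly pseudoconvex, so Pinchuk's scaling converges there, with limit model $|z|^2$. Thus (b) follows from Lemma~\ref{lem:contr} as before.

Suppose now that $|w(p)|>2/3$. We have
\[
|\zeta^{\otimes N}-z^{\otimes N}|\ge c|\zeta-z||z|^{N-1}\qquad\text{for }|\zeta-z|\le c|z|.
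\]
Take for $z$ the component of $p_\delta$. Either $|z|^N\le C_R\delta^{1/2}$, or the path cannot reach the sphere $|\zeta-z|=c|z|$. In both cases $E\le C_R\delta^{1/2}$ for the components of $p_\delta$ and $q_\delta$.

Now write $p_{\delta'}=(z,w)$ and $q_{\delta'}=(z',w')$. These points differ from $p_\delta$ and $q_\delta$ by $O(\delta')$. So, for $\delta_0$ small and $A$ large,
\begin{equation}\label{eq:top}
E(z,z')\le\tau:=\sqrt{\delta'},\qquad|1-\langle\Psi(q_{\delta'}),\Psi(p_{\delta'})\rangle|\le C\delta'.
\end{equation}
Put $a(\zeta)=\langle G(\zeta)-G(z),G(z)\rangle$ and $w_1=(1-C_1\delta')w$, and consider the holomorphic map
$j(\zeta)=(\zeta,\,w_1-a(\zeta)/\bar w_1)$. On $\mathcal B$ we have
\[
|\Psi\circ j|^2=|w_1|^2+|G(z)|^2+O(\tau^2)\le1-\delta'
\]
if the constant $C_1$ is large. Hence $j(\mathcal B)\subset\Omega$, and $k_\Omega(j(z),j(z'))\le C$ by Lemma~\ref{lem:chain}.

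By \eqref{eq:top}, $w'=w-a(z')/\bar w+O(\delta')$. Thus $j(z')$ and $q_{\delta'}$ lie in the same round disc $\Omega\cap(\{z'\}\times\C)$. They are within $C\delta'$ of each other and at least $c\delta'$ from its boundary. So their distance is bounded. The same holds for $j(z)$ and $p_{\delta'}$. This proves (b), and $\Omega$ is Gromov hyperbolic.

\subsection{Surfaces without polynomial curves}
Assume that $X$ contains no nonconstant polynomial curve. A tangent of a conic, or an inflectional tangent of a cubic, meets the curve in one point only. Hence $d\ge4$, and $Y$ is a hyperbolic Riemann surface.

\begin{lemma}\label{lem:hurw}
Let $f_\nu$ be holomorphic maps from a round disc to $\C^3$ such that each $h\circ f_\nu$ is a nonzero constant. If $f_\nu\to f\not\equiv0$ locally uniformly, then $f$ has no zeros.
\end{lemma}

\begin{proof}
Among all counterexamples choose a zero of the least possible order $k$, and place it at $0$. Write $f=a_kt^k+\cdots$, and take a linear form $\ell$ with $\ell(a_k)\ne0$. By Hurwitz's theorem, after small translations we may assume $(\ell\circ f_\nu)^{(k-1)}(0)=0$. Write $f_\nu=\sum a_{j\nu}t^j$ and put
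$\tau_\nu=\max_{j<k}|a_{j\nu}|^{1/(k-j)}$.
Then $\tau_\nu\to0$, and $\tau_\nu>0$ since $f_\nu(0)\ne0$.

The maps $\tau_\nu^{-k}f_\nu(\tau_\nu t)$ subconverge to a polynomial curve $g\ne a_kt^k$ with leading term $a_kt^k$. The function $h\circ g$ is constant, and by our assumption it is zero. Since $Y$ is not rational, $g=g_1a_k$ for a monic polynomial $g_1\ne t^k$ of degree $k$. This polynomial has no term of degree $k-1$. So it has two distinct zeros, and $g$ is a counterexample with a zero of order less than $k$.
\end{proof}

\begin{lemma}\label{lem:grad}
There is $C$ with the following property. For every $M$ there is $c_M>0$ such that
\[
\bigl|\nabla\log|f|\bigr|(0)\le C\log\frac1{|f(0)|}
\]
for every disc $f$ in the unit ball of $\C^3$ such that $h\circ f$ is a nonzero constant of modulus less than $c_M$ and $1\le\log(1/|f(0)|)\le M$.
\end{lemma}

\begin{proof}
By Montel's theorem and Lemma~\ref{lem:hurw}, it suffices to prove the estimate for discs $f$ in $\{h=0\}\setminus\{0\}$ with $|f|\le1$ and $|f(0)|\le1/e$. The Laplacian of $\log|f|$ is, up to a constant factor, the pullback of the Fubini--Study form by $[f]:\D\to Y$. By the Schwarz lemma it is uniformly bounded on $\D_{1/2}$. So the nonnegative function $-\log|f|$ differs there from a positive harmonic function by a function of bounded $C^1$ norm. Harnack's inequality gives the estimate.
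\end{proof}

It remains to embed large squares in $\Omega$. Fix a large $L$ and a unit vector $b$ with $h(b)=0$, and let $\e\to0$. By the implicit function theorem, near any fixed compact subset of $\C\setminus\{0\}$ there are holomorphic maps $\zeta_\e(t)=tb+o(1)$ with $h\circ\zeta_\e=\e^{1/2}$. Put $H_\e=\e^{d+1/2}$ and
\[
\sigma(s)=\Bigl(\e\,\zeta_\e\bigl(\exp(-e^{3L+s_1})\bigr),\ \sqrt{1-H_\e^2}-\e^{2N}e^{s_2}\Bigr),\qquad s\in[-L,L]^2.
\]
Replacing $e^{s_j}$ by $e^{s_j}(1+v_jt/2)$, with $|v|=1$, gives discs in $\Omega$. Hence $\sigma$ is $2$-Lipschitz. The depth of $\sigma(s)$ is comparable to $\e^{2N}e^{s_2}$. By condition (a),
\[
k_\Omega(\sigma(s),\sigma(s'))\ge c|s_2-s_2'|-C.
\]

Let $\mathcal K$ be the $k_\Omega$-ball of radius $7L$ about $\sigma(0)$. By \eqref{eq:ball}, on $\mathcal K$ we have $|z|\le\frac12e^{4L}\e$ and $|h(z)-H_\e|\le Ce^{7L}\e^N=o(H_\e)$. Therefore
\[
\Theta(z,w)=e^{-4L}\e^{-1}\bigl(H_\e/h(z)\bigr)^{1/d}z
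\]
maps $\mathcal K$ holomorphically into the unit ball, and $h\circ\Theta=e^{-4Ld}\e^{1/2}$.

Let $\phi$ be the function $\log\log(1/|\Theta|)$, truncated to the interval $[0,5L]$. A disc in $\Omega$ centered within distance $6L+1$ of $\sigma(0)$ maps $\D_{1/2}$ into $\mathcal K$. So, for small $\e$, Lemma~\ref{lem:grad} gives $|d\phi|\le CK_\Omega$ on that smaller ball, with $C$ independent of $L$. This ball contains all nearly minimizing paths between points of the square. Since $\phi(\sigma(s))=3L+s_1+O(1)$, we get
\[
k_\Omega(\sigma(s),\sigma(s'))\ge c|s_1-s_1'|-C.
\]
Thus all large squares embed quasi-isometrically with uniform constants. By Section~4.1, $\Omega$ is not Gromov hyperbolic. This completes the proof of Theorem~\ref{thm:C}. \qed

\end{document}
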